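\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\e}{\varepsilon}
\newcommand{\gm}{\mathsf{gm}}
\newcommand{\TF}{\mathsf{TF}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dd}{\,\mathrm{d}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

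\title[Critical heavy-tailed last passage percolation]{Sharp asymptotics and fluctuations in critical heavy-tailed last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Planar last passage percolation (LPP) with i.i.d.\ weights is critical when the weights have an inverse quadratic tail. Weights of all sizes then contribute, and the passage time $L_n$ across an $n\times n$ box exceeds linear growth by a logarithmic factor. Ganguly, Ginsburg and Nam proved a lower bound of order $n(\log n)^{3/4}/\log\log n$, and Baslingker, Spivak and Vir\'ag recently showed that $\E L_n$ is of order $n(\log n)^{3/4}$.

We prove that $L_n/(n(\log n)^{3/4})$ converges almost surely. The limit is given by a Poisson variational problem and depends on the weights only through their tail constant, and the limit shape is a multiple of $\sqrt{xy}$. We also determine both fluctuation scales up to constant factors: the passage time fluctuates by $n(\log n)^{-1/4}$, and the geodesic deviates from the diagonal by $n(\log n)^{-1/2}$. The corresponding statements are proved in every dimension.
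\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The geometry of a random growth model is decided by a competition between the gain from visiting favorable parts of the environment and the cost of the detours needed to reach them. At a critical point this competition is equally strong on all scales, and power laws acquire logarithmic corrections. This paper computes those corrections for last passage percolation with critical heavy tails.

\begin{definition}[Last passage percolation]
Let $d\ge1$ and $q\coloneqq d+1$, and let $(X(p))_{p\in\Z^q}$ be i.i.d.\ copies of a non-negative random variable $X$. A \emph{directed path} increases one coordinate by one at each step. For $u\preceq v$ in the coordinatewise order, set
\[
L(u,v)\coloneqq\max_\pi\sum_{p\in\pi\setminus\{u\}}X(p),
\]
the maximum being over directed paths from $u$ to $v$. A maximizing path is a \emph{geodesic}. We write $\one\coloneqq(1,\dots,1)$ and $L_n\coloneqq L(0,n\one)$. Omitting the first weight is a convenience which affects none of the results.
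\end{definition}

\subsection*{Heavy tails and the critical exponent}
Suppose that $\P(X>s)$ decays like $s^{-\alpha}$. If $\alpha>q$, then $L_n$ grows linearly \cite{CGGK,Mar02,Mar04}. If $\alpha<q$, then a few exceptional weights determine $L_n$, and Hambly and Martin \cite{HM} proved that $n^{-q/\alpha}L_n$ has a random limit in distribution. We study the boundary between these regimes. Throughout the paper we assume that
\begin{equation}\label{tail}
\P(X>s)\sim C_0s^{-q}\quad\text{as }s\to\infty,\qquad\text{and we put}\qquad \nu\coloneqq\frac{d+2}{2(d+1)}.
\end{equation}
In the plane, $q=2$ and $\nu=3/4$.

The rigorous study of this case was begun by Ganguly, Ginsburg and Nam \cite{GGN}. Their main theorem states that, in the plane,
\begin{equation}\label{ggn}
\P\Bigl(L_n\ge c\,\frac{n(\log n)^{3/4}}{\log\log n}\Bigr)\ge1-e^{-(\log n)^{97}}
\end{equation}
for large $n$, and they gave the analogue with exponent $\nu$ in higher dimensions. They also showed that $L_n-\E L_n$ is at most of order $n$. They predicted that both this fluctuation and the distance of the geodesic from the diagonal are smaller than $n$ by polylogarithmic factors, without proposing exponents.

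Baslingker, Spivak and Vir\'ag \cite{BSV} then showed that the exponent $\nu$ is correct:
\begin{equation}\label{bsv}
c\,n(\log n)^\nu\le\E L_n\le C\,n(\log n)^\nu .
\end{equation}
This is one consequence of their determination, up to constants, of the time constant for arbitrary weight distributions; see \cite{BSV2} for the extension to greedy lattice animals. The bounds \eqref{bsv} leave open whether $L_n/(n(\log n)^\nu)$ converges, and they do not identify either fluctuation scale. We settle these three questions.

\subsection{Main results}
The limiting constant comes from a continuum problem. Take a Poisson process of points $(\tau,\xi,y)\in(0,\infty)\times\R^d\times(1,\infty)$ with intensity $qy^{-q-1}\dd\tau\dd\xi\dd y$, and let
\begin{equation}\label{Mdef}
\cM(T)\coloneqq\E\sup\Biggl\{\sum_{i=1}^ky_i-\sum_{i=0}^k\frac{|\xi_{i+1}-\xi_i|^2}{2(\tau_{i+1}-\tau_i)}\Biggr\}.
\end{equation}
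The supremum is over $k\ge0$ and Poisson points with $0<\tau_1<\dots<\tau_k<T$, where $(\tau_0,\xi_0)=(0,0)$ and $(\tau_{k+1},\xi_{k+1})=(T,0)$. We call the second sum the \emph{energy}.

\begin{maintheorem}[Law of large numbers and limit shape]\label{thm:lln}
The limit
\[
a_d\coloneqq\lim_{T\to\infty}\frac{\cM(T)}{T\log T}
\]
exists and lies in $(0,\infty)$. Assume \eqref{tail}, and let $\kappa\coloneqq\sqrt q\,C_0^{1/q}(a_d/\nu)^\nu$. Then for every $v\in(0,\infty)^q$,
\[
\frac{L(0,\lfloor nv\rfloor)}{n(\log n)^\nu}\longrightarrow\kappa\,(v_1\cdots v_q)^{1/q}\qquad\text{almost surely and in }L^1.
\]
Moreover, for every $\e>0$ there is $c>0$ such that $\P\bigl(L_n\ge(\kappa-\e)n(\log n)^\nu\bigr)\ge1-e^{-n^c}$ for all large $n$.
\end{maintheorem}

In the plane, this says that
\[
L_n\sim\sqrt{2C_0}\;n\Bigl(\frac43\,a_1\log n\Bigr)^{3/4}\qquad\text{almost surely}.
\]
Theorem \ref{thm:lln} contains \eqref{ggn} and \eqref{bsv}, and its proof uses neither.

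The next result concerns fluctuations. We measure them in $L^1$, because $L_n$ has infinite variance when $d=1$.

\begin{maintheorem}[Fluctuations of the passage time]\label{thm:fluc}
Assume \eqref{tail}. There are $c,C>0$ such that for all large $n$,
\[
c\,n(\log n)^{\nu-1}\le\E|L_n-\E L_n|\le C\,n(\log n)^{\nu-1}.
\]
Moreover, $\liminf_{n}\P\bigl(L_n-\E L_n>s\,n(\log n)^{\nu-1}\bigr)>0$ for every $s>0$.
\end{maintheorem}

For a path $\Gamma$ from $0$ to $n\one$, let $\TF(\Gamma)$ be the largest distance from a site of $\Gamma$ to the line $\R\one$.

\begin{maintheorem}[Transversal fluctuations]\label{thm:tf}
Assume \eqref{tail}. There is $C>0$ such that for all large $n$ and all $s>0$,
\[
\P\Bigl(\text{some geodesic $\Gamma$ for $L_n$ has }\TF(\Gamma)>\frac{sn}{\sqrt{\log n}}\Bigr)\le\frac C{s^2},
\]
and for all $s\ge2$,
\[
\limsup_{n\to\infty}\P\Bigl(\text{some geodesic $\Gamma$ for $L_n$ has }\TF(\Gamma)<\frac{n}{s\sqrt{\log n}}\Bigr)\le\frac C{\log s}.
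\]
\end{maintheorem}

\begin{remark}
In the plane the two scales are $n(\log n)^{-1/4}$ and $n(\log n)^{-1/2}$. This confirms the prediction of \cite{GGN}. It also confirms the mechanism suggested there: the largest weight in a strip of width $n(\log n)^{-1/2}$ around the diagonal is of order $n(\log n)^{-1/4}$. The transversal scale is the same in all dimensions.
\end{remark}

\begin{remark}
We have no closed formula for $a_d$. Theorem \ref{thm:fluc} shows that the centered and rescaled passage times are tight with non-degenerate subsequential limits, but we do not prove that they converge in distribution. We do not treat the branching random walk, the second model of \cite{GGN}.
\end{remark}

\subsection*{Related variational problems}
Poisson models with a quadratic penalty arise in the study of the randomly forced Burgers equation \cite{BCK} and of heavy-tailed polymers \cite{BT}. Such a model is the main tool of \cite{BSV}, where its growth rate is determined up to constants.

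The exponent $3/4$ also appears in minimax grid matching \cite{LS}. For a related isoperimetric problem in planar white noise, Cheng, Otto and Palmieri \cite{COP} proved that the expected optimum in a ball of radius $n$ is asymptotic to $(\frac43a^*\log n)^{3/4}$. Here $a^*$ is the growth constant of a quadratic problem studied in \cite{OPW,OP}. They also bounded the fluctuations from above by $(\log n)^{-1/4}\log\log n$. Our recursion over scales, and hence the form of $\kappa$, are the same as theirs. Their model is Gaussian and rotation invariant. Ours has neither property, and the estimates that justify the recursion are different.

\subsection*{Organization}
Section \ref{sec:ideas} describes the argument informally. Section \ref{sec:prelim} contains notation and two general lemmas. Theorem \ref{thm:lln} is proved in Section \ref{sec:main}, and Theorems \ref{thm:fluc} and \ref{thm:tf} in Section \ref{sec:fluc}.

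\section{Proof ideas}\label{sec:ideas}

This section is heuristic, and we take $d=1$. Let $\lambda=\lambda(w)$ be the diagonal time constant when all weights larger than $w$ are removed. In a Poisson environment, invariance under area-preserving maps would force the limit shape of the remaining weights to be $\lambda\sqrt{xy}$. Following a slope $\delta$ relative to the diagonal for a time $\ell$ would then cost about $\lambda\delta^2\ell$. A detour to collect a weight of size $w$ is worthwhile if $\lambda\delta^2\ell\approx w$, and such a weight is available if $\delta\ell^2\approx w^2$. These relations give
\[
\delta=\lambda^{-2/3},\qquad w/\ell=\lambda^{-1/3}.
\]
So each new scale of weights adds about $\lambda^{-1/3}$ to the time constant. In these units the weights above $w$ form the Poisson process of \eqref{Mdef}, and the cost of detours becomes the energy. We therefore expect
\[
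\frac{\mathrm d\lambda}{\mathrm d\log w}\approx a\,\lambda^{-1/3}
\]
for a constant $a$. The solution is $\lambda\approx(\frac43a\log w)^{3/4}$. Taking $\ell=n$ then predicts the fluctuation scales $w$ and $\delta n$.

To prove this, all errors must be kept at the order $\lambda^{-1/3}$ of a single scale. There are three difficulties.

First, the lattice has no area-preserving symmetry, and an error of order one in the limit shape would hide the curvature at slope $\delta$. We map one box into another of the same volume, at the price of a small fraction of the \emph{small} weights only (Lemma \ref{lem:reshape}). The error is then proportional to the change of direction, with a coefficient of order $\log\lambda$.

Second, we need the small weights to be concentrated uniformly over the possible ways of visiting the large ones. Lemma \ref{lem:exp} bounds exponential moments of a passage time by the \emph{mean} passage time for slightly larger weights. The resulting excess in the time constant can be bounded by half of the excess at the previous scale, plus $O(\lambda^{-1/3})$. This contraction is Lemma \ref{lem:key}.

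Third, the mean at length $\ell$ must be within $O(w)$ of $\lambda\ell$. This follows from a second contraction (Lemma \ref{lem:deficit}).

With these estimates, raising the cutoff from $w$ to $Tw$ increases $\lambda$ by about $\lambda^{-1/3}\cM(T)/T$, with an error that is negligible for large $T$. Since $T$ is arbitrary, this proves at once that $\lambda(w)^{4/3}/\log w$ and $\cM(T)/(T\log T)$ converge.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
Logarithms are natural. The constants $c,C$ may change from line to line. Unless indicated otherwise they depend only on $d$ and the law of $X$. We write $\ind$ for an indicator, $|\cdot|$ for the Euclidean norm, and $\R_+,\Z_+$ for the non-negative reals and integers. The relation $p\prec p'$ means $p\preceq p'$ and $p\ne p'$. A \emph{chain} is a totally ordered set of sites. Every chain in the box $[u,v]$ lies on a directed path from $u$ to $v$.

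After multiplying the weights by a constant, we assume that
\begin{equation}\label{norm}
C_0=q^{-q/2},\qquad\text{so that}\qquad\kappa=(a_d/\nu)^\nu.
\end{equation}

For $v\in\R^q$ define its \emph{time} and its \emph{transversal part} by
\[
t(v)\coloneqq\frac{v_1+\dots+v_q}q,\qquad x(v)\coloneqq v-t(v)\one .
\]
For $v\in\R_+^q$ let $\gm(v)\coloneqq(v_1\cdots v_q)^{1/q}$ and $\Delta(v)\coloneqq t(v)-\gm(v)$. The function $\Delta$ is convex and homogeneous, hence subadditive. By Taylor expansion and compactness, for $v\ne0$ with $t=t(v)$ and $x=x(v)$,
\begin{equation}\label{Delta}
\Delta(v)=\frac{|x|^2}{2qt}\Bigl(1+O\Bigl(\frac{|x|}t\Bigr)\Bigr),\qquad c\,\frac{|x|^2}t\le\Delta(v)\le C\,\frac{|x|^2}t .
\end{equation}
We let $\Lambda\coloneqq\{z\in\Z^q:t(z)=0\}$, a lattice of rank $d$.

For i.i.d.\ non-negative weights $V$, let $L_V$ be the passage time and $G_V(v)\coloneqq\E L_V(0,v)$. We drop the subscript when $V=X$. The variable $L_V(u,v)$ depends only on the sites $p$ with $t(u)<t(p)\le t(v)$, so passage times across disjoint time intervals are independent. In $v$, the function $G_V$ is non-decreasing, superadditive and symmetric under permutations. In the weights, it is monotone and convex, and $G_{V+V'}\le G_V+G_{V'}$. For bounded $V$, the limit shape
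\[
g_V(v)\coloneqq\lim_{n\to\infty}G_V(\lfloor nv\rfloor)/n,\qquad v\in\R_+^q,
\]
exists, is homogeneous, and satisfies $G_V\le g_V$ on $\Z_+^q$ \cite{Mar04}.

We use the following special case of Martin's bound for greedy lattice animals.

\begin{proposition}[{\cite[Theorem 2.3]{Mar02}}]\label{prop:martin}
There is $C=C(d)$ such that, for i.i.d.\ non-negative weights $V$ and $v\in\Z_+^q$, the expected maximal weight of a chain in $[0,v]$ is at most $C(t(v)+1)\int_0^\infty\P(V>s)^{1/q}\dd s$.
\end{proposition}

\subsection{Exponential moments}
For $\theta\ne0$ and $y\ge0$, let $\phi_\theta(y)\coloneqq(e^{\theta y}-1)/\theta\ge0$. Then
\begin{equation}\label{phi}
|\phi_\theta(y)-y|\le|\theta|y^2\qquad\text{if }|\theta|y\le1.
\end{equation}
The next inequality is in the spirit of the infimum convolution inequalities of Maurey \cite{Mau}.

\begin{lemma}[Exponential moments through means]\label{lem:exp}
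For bounded $V\ge0$, all $\theta\ne0$ and all $v\in\Z_+^q$,
\[
\log\E e^{\theta L_V(0,v)}\le\theta\,G_{\phi_\theta(V)}(v).
\]
\end{lemma}

\begin{proof}
As a function of a single weight $y\ge0$, the passage time has the form $f(y)=A+(y-B)_+$ with $B\in[0,\infty]$. If $\theta>0$, then $\phi_\theta'\ge1$, and so $\phi_\theta((y-B)_+)\le(\phi_\theta(y)-B)_+$. If $\theta<0$, then $0\le\phi_\theta'\le1$, and the reverse inequality holds. Using $\log z\le z-1$, we get in both cases
\begin{equation}\label{onecoord}
\log\E e^{\theta f(V)}\le\theta A+\theta\,\E\phi_\theta\bigl((V-B)_+\bigr)\le\theta\,\E f(\phi_\theta(V)).
\end{equation}
Enumerate the weights in $[0,v]$ as $V_1,\dots,V_N$. Let $H_k$ be the passage time after replacing $V_1,\dots,V_k$ by their images under $\phi_\theta$ and averaging over these $k$ variables. Write $\E_{k+1}$ for the average over $V_{k+1}$. The map $Z\mapsto\log\E_{k+1}e^{\theta Z}$ is convex. Hence Jensen's inequality and \eqref{onecoord} give $\log\E_{k+1}e^{\theta H_k}\le\theta H_{k+1}$. Therefore $\E e^{\theta H_0}\le\E e^{\theta H_1}\le\dots\le e^{\theta H_N}$, which is the claim.
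\end{proof}

\subsection{Boxes of equal volume}

\begin{lemma}[Reshaping a box]\label{lem:reshape}
Given $B,K\ge1$, there is $C=C(d,B,K)$ with the following property. Let $V\ge0$ satisfy $\P(V>s)\le Bs^{-q}$ for all $s>0$. Let $m\ge2$ be an integer, let $n\ge m^2$, and let $v,v'\in\Z^q\cap[n/K,Kn]^q$ satisfy $\gm(v)\le\gm(v')$. Then
\[
G_V(v')\ge\Bigl(1-\frac Cm\Bigr)G_V(v)-C\Bigl(|v-v'|+\frac nm\Bigr)\log m .
\]
\end{lemma}

\begin{proof}
Since $\E V\le C$, it suffices to prove this for $\bar G(v)\coloneqq G_V(v)+\E V$, the expected maximal weight of a chain in $[0,v]$.

\emph{Step 1: an injection of the lattice.} Let $b_i\coloneqq\lceil mv_i'/v_i\rceil$ and $r\coloneqq\max_ib_i\le Cm$. Let $S\coloneqq\{0,\dots,m-1\}^q$ and $S'\coloneqq\prod_i\{0,\dots,b_i-1\}$. Since $\prod_ib_i\ge m^q$, there is an injection $\sigma:S\to S'$ which fixes $S\cap S'$ pointwise. Write $p\in\Z_+^q$ as $mz+j$ with $j\in S$, and define
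\[
f(p)_i\coloneqq b_iz_i+\sigma(j)_i,\qquad f_0(p)_i\coloneqq b_iz_i+\min\{j_i,b_i-1\}.
\]
Call $p$ \emph{displaced} if $j\notin S'$. The map $f$ is injective and $f_0$ is order preserving. They agree at sites that are not displaced, and they differ by at most $r$ in each coordinate at all sites.

Partition $\Z_+^q$ into \emph{blocks} of side $m^2$, indexed by $\zeta(p)\coloneqq\lfloor p/m^2\rfloor$. Put $k(p)\coloneqq\sum_i\zeta(p)_i$ and
\[
F(p)\coloneqq f(p)+2rk(p)\one .
\]
If $k(p)<k(p')$, then $\zeta(p)_i<\zeta(p')_i$ for some $i$, and so $F(p)_i<F(p')_i$. Together with the injectivity of $f$, this shows that $F$ is injective. Moreover, if $p\preceq p'$, then
\begin{equation}\label{order}
F(p)\preceq F(p')\quad\text{if $p,p'$ lie in different blocks, or if neither is displaced.}
\end{equation}
For $U\in S$ and $p\in U+[0,v]$ we have $F(p)_i\le(v_i/m+2)b_i+Crn/m^2\le v_i'+Cn/m$. So $F$ maps $U+[0,v]$ into $[0,v'']$, where $v''\coloneqq v'+\lceil Cn/m\rceil\one$. Move each weight $V(p)$ to $F(p)$, and give the remaining sites independent copies of $V$. The new field is again i.i.d.

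\emph{Step 2: transporting a chain.} Let $U$ be uniform on $S$ and independent of the weights. Let $\Gamma$ be a heaviest chain in $U+[0,v]$, with ties broken in a translation invariant way. Then $\Gamma-U$ and the weights along it are independent of $U$. Put $M\coloneqq m^5$, and call a block \emph{heavy} if it contains a weight larger than $M$. In each heavy block keep only a heaviest site of $\Gamma$. In every other block delete the displaced sites of $\Gamma$. By \eqref{order}, $F$ maps the remaining sites to a chain in $[0,v'']$. We bound the two losses.

Each site $U+p$ is displaced with probability at most $\sum_i(1-b_i/m)_+\le C|v-v'|/n$. By Proposition \ref{prop:martin}, the weights not exceeding $M$ on $\Gamma$ have expected sum at most $Cn\log M$. So the expected loss outside heavy blocks is at most $C|v-v'|\log m$.

Let $Z_\zeta$ be the second largest weight of the block $\zeta$ if this block is heavy, and $0$ otherwise. A chain has at most $qm^2$ sites in a block, so the loss in a heavy block is at most $qm^2Z_\zeta$. The $Z_\zeta$ are i.i.d., and
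\[
\P(Z_\zeta>s)\le m^{4q}\,\P(V>M\vee s)\,\P(V>s),\qquad\text{so}\qquad\int_0^\infty\P(Z_\zeta>s)^{1/q}\dd s\le Cm^4\,\frac{\log M}M .
\]
The blocks met by $\Gamma$ form a chain in a box of side $Cn/m^2$. By Proposition \ref{prop:martin}, the expected loss in heavy blocks is at most $Cnm^4(\log M)/M\le C(n/m)\log m$. We conclude that
\[
\bar G(v'')\ge\bar G(v)-C(|v-v'|+n/m)\log m .
\]

\emph{Step 3: thinning.} Independently for each $i$, choose a uniformly random subset of $\{0,\dots,v_i''\}$ of size $v_i'+1$. The product of these sets is order isomorphic to $[0,v']$, and it contains any given site of $[0,v'']$ with probability at least $1-C/m$. Intersecting it with a heaviest chain of $[0,v'']$ gives $\bar G(v')\ge(1-C/m)\bar G(v'')$.
\end{proof}

\section{Critical heavy-tailed last passage percolation}\label{sec:main}

For $w\ge2$ and $\beta\in[0,1]$, define
\[
Y_w\coloneqq X\ind_{X\le w},\qquad Y_{w,\beta}\coloneqq Y_w+\beta Y_w^2/w .
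\]
We abbreviate $G_w\coloneqq G_{Y_w}$, $g_{w,\beta}\coloneqq g_{Y_{w,\beta}}$, $\lambda_\beta(w)\coloneqq g_{w,\beta}(\one)$ and $\lambda(w)\coloneqq\lambda_0(w)$. Proposition \ref{prop:martin} gives, for $R\ge2$,
\begin{equation}\label{apriori}
\lambda(w)\le C\log w,\qquad0\le\lambda(Rw)-\lambda(w)\le C\log R,\qquad G_{Y_w^2/w}(v)\le Ct(v).
\end{equation}
In particular $0\le\lambda_\beta(w)-\lambda(w)\le C$.

We also have $\lambda(w)\to\infty$, by a standard argument (compare \cite{CGGK}). Otherwise monotone convergence would bound $G(n\one)/n$, and $L_n/n$ would be almost surely bounded by Kingman's theorem. But $\E X^q=\infty$, so the Borel--Cantelli lemma gives $\limsup_nn^{-1}\max_{p\in[0,n\one]}X(p)=\infty$.

To each large $w$ we attach the parameters
\begin{equation}\label{params}
\lambda=\lambda(w),\qquad\rho\coloneqq\lambda^{-d/(d+2)},\qquad\delta\coloneqq(\rho/\lambda)^{1/2},\qquad\ell\coloneqq w/\rho .
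\end{equation}
We show the argument of these functions only when it may differ from $w$. They satisfy
\begin{equation}\label{ident}
\lambda\delta^2\ell=w,\qquad\ell(\delta\ell)^d=w^q .
\end{equation}
The function $\rho$ is non-increasing, and $\rho(Rw)/\rho(w)\to1$ for fixed $R$ by \eqref{apriori}. In statements that hold ``for large $w$'', the threshold may depend on the parameters fixed beforehand.

Theorem \ref{thm:lln} follows from two propositions.

\begin{proposition}[Finite-size estimates]\label{prop:finite}
Fix $\eta\in(0,1)$ and $T\ge1$. The following hold for large $w$, with $C$ independent of $\eta$ and $T$.
\begin{enumerate}[label=(\roman*)]
\item\label{f1} For all $v\in\Z_+^q$, we have $G_w(v)\ge\lambda t(v)-(1+\eta)\lambda\Delta(v)-C(w+\rho t(v))$.
\item\label{f2} The variables $w^{-1}\bigl(L(0,v)-\lambda t(v)+\frac12\lambda\Delta(v)\bigr)_+$, indexed by large $w$ and by $v\in\Z_+^q$ with $t(v)\le T\ell$, are uniformly integrable.
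\item\label{f3} For all integers $0\le n\le2\ell$, we have $|G(n\one)-\lambda n|\le Cw$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Increments of the time constant]\label{prop:incr}
The function $\cM$ is finite, and $\cM(T)\ge cT\log T$ for large $T$. Let $I(w,T)\coloneqq(\lambda(Tw)-\lambda(w))/\rho(w)$. For every $\e\in(0,\frac12)$ there is $C_\e$ such that for all $T\ge2$,
\[
\frac{\cM((1-\e)T)}T-C_\e\le\liminf_{w\to\infty}I(w,T)\le\limsup_{w\to\infty}I(w,T)\le\frac{\cM((1+\e)T)}T+C_\e .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lln}]
\emph{The constant.} Since $1/\nu=1+d/(d+2)$ and $\lambda(Tw)\sim\lambda(w)$, the mean value theorem gives
\[
\nu\bigl(\lambda(Tw)^{1/\nu}-\lambda(w)^{1/\nu}\bigr)=(1+o(1))\,I(w,T).
\]
Sum this along $w=T^j$ and interpolate by monotonicity. Proposition \ref{prop:incr} gives
\[
\frac{\cM((1-\e)T)/T-C_\e}{\log T}\le\liminf_{w\to\infty}\frac{\nu\lambda^{1/\nu}}{\log w}\le\limsup_{w\to\infty}\frac{\nu\lambda^{1/\nu}}{\log w}\le\frac{\cM((1+\e)T)/T+C_\e}{\log T}.
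\]
The two middle terms are finite and do not depend on $T$ or $\e$. Take the limit superior in $T$ on the left and the limit inferior on the right, and then let $\e\to0$. This shows that $a_d$ exists and is finite, and that
\begin{equation}\label{lambdaasym}
\lambda(w)\sim\kappa(\log w)^\nu .
\end{equation}
The first assertion of Proposition \ref{prop:incr} gives $a_d>0$.

\emph{The mean.} Put $w_n\coloneqq n\rho(n)$. By \eqref{lambdaasym},
\begin{equation}\label{wn}
\ell(w_n)\sim n,\qquad w_n\asymp n(\log n)^{\nu-1},\qquad\delta(w_n)\asymp(\log n)^{-1/2}.
\end{equation}
Proposition \ref{prop:finite}\ref{f3} gives $G(n\one)\sim\kappa n(\log n)^\nu$. Now fix $v\in(0,\infty)^q$. Apply Lemma \ref{lem:reshape} with $V=X$ and fixed $m$, comparing $\lfloor nv\rfloor$ with the two cubes whose sides are $\gm(\lfloor nv\rfloor)$ rounded down and up. The additive error is $O(n)$. Letting $n\to\infty$ and then $m\to\infty$ gives $G(\lfloor nv\rfloor)\sim\kappa\,\gm(v)\,n(\log n)^\nu$.

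\emph{Concentration.} Lemma \ref{lem:exp} with $\theta=\pm1/u$, together with \eqref{phi} and \eqref{apriori}, gives for $u\ge2$, $s>0$ and $z\in\Z_+^q$
\begin{equation}\label{crude}
\P\bigl(|L_{Y_u}(0,z)-G_u(z)|>Ct(z)+s\bigr)\le2e^{-s/u}.
\end{equation}
Take $z=\lfloor nv\rfloor$ and $u=n(\log n)^{5/(4q)}$, and let constants depend on $v$. Some weight in $[0,z]$ exceeds $u$ with probability at most $C(\log n)^{-5/4}$. Also $0\le G(z)-G_u(z)\le Cn^qu^{1-q}\le Cn$. Since $\nu\ge3/(2q)$, it follows that for large $n$,
\[
\P\bigl(|L(0,z)-G(z)|>\e n(\log n)^\nu\bigr)\le C(\log n)^{-5/4}+2\exp\bigl(-\tfrac\e2(\log n)^{1/(4q)}\bigr).
\]
This is summable along every geometric sequence of $n$. As $L(0,\lfloor nv\rfloor)$ is non-decreasing in $n$, almost sure convergence follows. Scheff\'e's lemma gives convergence in $L^1$.

Finally take $z=n\one$, $u=n^{1-\e'}$ and $s=n$ in \eqref{crude}. By Proposition \ref{prop:finite}\ref{f1}, we have $L_n\ge\lambda(u)n-Cn$ with probability at least $1-2e^{-n^{\e'}}$. For small $\e'$, this and \eqref{lambdaasym} give the last assertion.
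\end{proof}

The rest of this section proves the two propositions.

\subsection{Curvature}

\begin{lemma}\label{lem:curv}
Fix $\eta\in(0,1)$. For large $w$, all $\beta\in[0,1]$ and all $v\in\Z_+^q$,
\begin{align}
g_{w,\beta}(v)&\le(\lambda_\beta+\rho)t(v)-(1-\eta)\lambda\Delta(v),\label{curvU}\\
G_w(v)&\ge G_w(\lfloor\gm(v)\rfloor\one)-\eta\lambda\Delta(v)-\rho t(v)-w.\label{curvL}
\end{align}
\end{lemma}

\begin{proof}
Write $t=t(v)$, and call $v$ \emph{$K$-balanced} if $\min_iv_i\ge t/K$. Let $m\coloneqq\lceil\lambda^2\rceil$. The weights $Y_{w,\beta}\le2X$ satisfy the hypothesis of Lemma \ref{lem:reshape} with a common $B$, and $g_{w,\beta}(v)\le C\lambda t$.

Fix $K$, and suppose that $v$ is $K$-balanced with $t\ge m^2$. Let $j$ be $\gm(v)$ rounded up or down. Then $|v-j\one|\le C(|x(v)|+1)$. Apply Lemma \ref{lem:reshape} to $v$ and $j\one$, in the order dictated by their volumes. The total error is at most
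\begin{equation}\label{err}
C_K\Bigl(\frac{\lambda t}m+\Bigl(|x(v)|+\frac tm\Bigr)\log m\Bigr)\le\frac\eta4\lambda\Delta(v)+C_{K,\eta}\frac{(\log\lambda)^2}\lambda\,t\le\frac\eta4\lambda\Delta(v)+\rho t .
\end{equation}
The first inequality uses \eqref{Delta} and the inequality of arithmetic and geometric means. The second holds for large $w$ because $d/(d+2)<1$. Rounding up and passing to the limit shape, we obtain for every fixed $K$ and all $K$-balanced $v\in\R_+^q$
\begin{equation}\label{bal}
g_{w,\beta}(v)\le\lambda_\beta\,\gm(v)+\tfrac\eta4\lambda\Delta(v)+\rho t .
\end{equation}
Since $\lambda_\beta\ge\lambda$, this implies \eqref{curvU} for such $v$. Rounding down gives \eqref{curvL} for $K$-balanced $v$ with $t\ge m^2$. If $t<m^2$, then \eqref{curvL} is trivial, because $G_w(\lfloor\gm(v)\rfloor\one)\le\lambda m^2\le w$ by \eqref{apriori}.

Suppose now that $v$ is not $K$-balanced. The vector $\hat v\coloneqq v+(t/K)\one$ is $(K+1)$-balanced, and $\gm(v)\le\gm(\hat v)\le CK^{-1/q}t$. Choose $K$ large in terms of $\eta$. Then \eqref{bal} gives $g_{w,\beta}(v)\le g_{w,\beta}(\hat v)\le\eta\lambda t$, which implies \eqref{curvU} since $\Delta(v)\le t$. Also $G_w(\lfloor\gm(v)\rfloor\one)\le\lambda\gm(v)\le\eta\lambda\Delta(v)$, which implies \eqref{curvL}.
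\end{proof}

\subsection{Skeletons}
Fix $v\in\Z_+^q$ and consider sequences of sites
\[
P=(0=p_0\prec p_1\prec\dots\prec p_k\preceq p_{k+1}=v),\qquad k\ge0 .
\]
Put $|P|\coloneqq k$, $X(P)\coloneqq\sum_{i=1}^kX(p_i)$ and $\Delta(P)\coloneqq\sum_{i=0}^k\Delta(p_{i+1}-p_i)$. Deleting sites does not increase $\Delta(P)$. We call $P$ a \emph{$u$-skeleton} if $X(p_i)>u$ for $1\le i\le k$. The $u$-skeleton of a path from $0$ to $v$ consists of all its sites other than $0$ with weight above $u$.

The following first moment bound is a lattice counterpart of the exponential insertion estimate in \cite{BSV}.

\begin{lemma}[Counting skeletons]\label{lem:count}
There are $C_1,w_0$ such that for all $u\ge w\ge w_0$, $\eta\in(0,1]$, $b>0$, $k\ge0$ and $v\in\Z_+^q$,
\[
\sum_{|P|=k}\P(X>u)^ke^{-\eta\lambda\Delta(P)/u}\le\bigl(C_1\eta^{-d/2}b^{-(d+2)/2}\bigr)^ke^{b\rho t(v)/u},
\]
where the sum is over all sequences as above.
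\end{lemma}

\begin{proof}
The first $k$ increments of $P$ have total time at most $t(v)$. So the left side is at most
\[
e^{b\rho t(v)/u}\Bigl(\P(X>u)\sum_{z\in\Z_+^q\setminus\{0\}}e^{-(b\rho t(z)+\eta\lambda\Delta(z))/u}\Bigr)^k .
\]
By \eqref{Delta} and $u\ge\lambda$, the sum of $e^{-\eta\lambda\Delta(z)/u}$ over the sites with $t(z)=j/q$ is at most $C(ju/(\eta\lambda))^{d/2}$. Summing over $j\ge1$ bounds the sum over $z$ by
\[
C\Bigl(\frac u{\eta\lambda}\Bigr)^{d/2}\Bigl(\frac u{b\rho}\Bigr)^{(d+2)/2}=Cu^q\eta^{-d/2}b^{-(d+2)/2}.
\]
It remains to use $\P(X>u)\le Cu^{-q}$.
\end{proof}

\begin{lemma}[Small weights along a skeleton]\label{lem:Xi}
For $J\ge0$ and $\eta\in(0,1]$ there is $A=A(J,\eta)$ such that the following holds for $w\ge w_0$. Let $\theta\in[\frac1{10w},\frac1w]$, and let $V\ge0$ be a bounded function of $X$ which vanishes when $X>w$. Define
\[
\Xi(v)\coloneqq\max_P\Biggl\{\sum_{i=0}^{|P|}\bigl(L_V(p_i,p_{i+1})-g_{\phi_\theta(V)}(p_{i+1}-p_i)\bigr)+Jw|P|-\eta\lambda\Delta(P)\Biggr\},
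\]
the maximum being over $w$-skeletons from $0$ to $v$. Then
\[
\E e^{\theta\Xi(v)}\le2e^{\theta A\rho t(v)}\qquad\text{and}\qquad\E\,\Xi(v)_+\le A(w+\rho t(v)).
\]
\end{lemma}

\begin{proof}
Bound $e^{\theta\Xi}$ by the sum over all skeletons. For a fixed sequence $P$, the expectation of its term factorizes over the time intervals $(t(p_i),t(p_{i+1})]$. On the event $X(p_{i+1})>w$, the weight $V(p_{i+1})$ vanishes. Hence, by Lemma \ref{lem:exp},
\[
\E\bigl[\ind_{X(p_{i+1})>w}\,e^{\theta L_V(p_i,p_{i+1})}\bigr]\le\P(X>w)\,\E e^{\theta L_V(p_i,p_{i+1})}\le\P(X>w)\,e^{\theta g_{\phi_\theta(V)}(p_{i+1}-p_i)}.
\]
The last interval is treated in the same way, without the indicator. Therefore
\[
\E e^{\theta\Xi(v)}\le\sum_{k\ge0}e^{Jk}\sum_{|P|=k}\P(X>w)^ke^{-\eta\lambda\Delta(P)/(10w)}.
\]
Apply Lemma \ref{lem:count} with $u=w$ and with $b$ so large that the resulting geometric series has ratio at most $1/2$. This gives the first bound. The second follows from Jensen's inequality and $e^{\theta\Xi_+}\le1+e^{\theta\Xi}$.
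\end{proof}

The case $V=0$ of Lemma \ref{lem:Xi} applies to
\[
\cN_{J,\eta}(v)\coloneqq\max_P\{Jw|P|-\eta\lambda\Delta(P)\}.
\]
We also need the lattice version of \eqref{Mdef}. For $\gamma>0$, let
\[
\Pi^\gamma(v)\coloneqq\frac1w\max_P\{X(P)-\gamma\lambda\Delta(P)\}.
\]
Both maxima are over $w$-skeletons from $0$ to $v$.

\begin{lemma}[Large weights]\label{lem:UI}
Fix $T\ge1$. The variables $\Pi^{1/4}(v)_+$, indexed by $w\ge w_0$ and $v$ with $t(v)\le T\ell$, are uniformly integrable.
\end{lemma}

\begin{proof}
For $i\ge0$ let $\eta_i\coloneqq(i+1)^{-2}/32$, so that $\sum_i2\eta_i\le1/8$. Let
\[
\Theta_i\coloneqq\max_P\Bigl(|P|-\frac{\eta_i\lambda\Delta(P)}{2^iw}\Bigr)_+,
\]
the maximum being over $2^iw$-skeletons. In a $w$-skeleton $P$, the sites with weight in $(2^iw,2^{i+1}w]$ contribute at most $2^{i+1}w\Theta_i+2\eta_i\lambda\Delta(P)$ to $X(P)$. Hence for every $j\ge0$,
\[
\Pi^{1/4}(v)_+\le\frac1w\,\cN_{2^j,1/8}(v)_++\sum_{i\ge j}2^{i+1}\Theta_i .
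\]
For fixed $j$, the first term has a bounded exponential moment by Lemma \ref{lem:Xi}. For the second, use Lemma \ref{lem:count} with $u=2^iw$ and $b=b_02^i$. Since $(d+2)/2\ge3/2$, we can fix $b_0$ so that
\[
r_i\coloneqq eC_1\eta_i^{-d/2}(b_02^i)^{-(d+2)/2}\le\tfrac12\,2^{-5i/4}\qquad\text{for all }i .
\]
Then $\E\Theta_i\le\E e^{\Theta_i}-1\le e^{b_0T}\sum_{k\ge1}r_i^k\le e^{b_0T}2^{-5i/4}$. So the second term has mean at most $Ce^{b_0T}2^{-j/4}$, which tends to $0$ as $j\to\infty$.
\end{proof}

\subsection{The contribution of one scale}

\begin{lemma}\label{lem:key}
For large $w$ and all $R\ge2$,
\[
\lambda_1(w)-\lambda(w)\le C\rho(w)\qquad\text{and}\qquad\lambda(Rw)-\lambda(w)\le C\rho(w)\log R .
\]
\end{lemma}

\begin{proof}
Let $D(w)\coloneqq\lambda_1(w)-\lambda(w)$. Take $\theta=1/(10w)$ and $V=Y_{w,1/10}$. Using \eqref{phi} and $V\le1.1\,Y_w$, we have
\[
\phi_\theta(V)\le Y_{w,1/2}\qquad\text{and}\qquad Y_{10w,1}\le V+20w\,\ind_{X>w}.
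\]
Let $P$ be the $w$-skeleton of a geodesic from $0$ to $n\one$ for the weights $Y_{10w,1}$. Define $\Xi$ with $J=20$ and $\eta=1/2$. Then, by \eqref{curvU} with $\eta=1/2$,
\[
L_{Y_{10w,1}}(0,n\one)\le\Xi(n\one)+\sum_ig_{w,1/2}(p_{i+1}-p_i)+\tfrac12\lambda\Delta(P)\le\Xi(n\one)+(\lambda_{1/2}+\rho)n .
\]
Take expectations, divide by $n$, and let $n\to\infty$. Convexity in the weights gives $\lambda_{1/2}\le\lambda+D(w)/2$, so Lemma \ref{lem:Xi} yields
\begin{equation}\label{contract}
\lambda(10w)+D(10w)\le\lambda(w)+\tfrac12D(w)+C\rho(w).
\end{equation}
We have $\lambda(10w)\ge\lambda(w)$ and $\rho(10w)\sim\rho(w)$. Therefore $D(10w)/\rho(10w)\le\frac23D(w)/\rho(w)+C$ for large $w$. The ratio $D/\rho$ is locally bounded, so it is bounded. Now \eqref{contract} gives $\lambda(10w)-\lambda(w)\le C\rho(w)$. Iterating, and using that $\rho$ is non-increasing, gives the second claim.
\end{proof}

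Combining Lemma \ref{lem:key} with \eqref{curvU}, for fixed $\eta\in(0,1)$ and large $w$ we have
\begin{equation}\label{gplus}
g_{w,1}(v)\le(\lambda+C\rho)t(v)-(1-\eta)\lambda\Delta(v),\qquad v\in\Z_+^q .
\end{equation}

\subsection{Finite-size estimates}
Let $\psi_w(n)\coloneqq\lambda n-G_w(n\one)$. This is non-negative and subadditive in $n$. Put $\Psi(w)\coloneqq\max_{0\le n\le\ell}\psi_w(n)$. We bound $\Psi$ by a block decomposition of the kind used by Alexander \cite{Ale}. To avoid a logarithmic loss, we round the ends of the blocks to a coarse grid and pay for the rounding with the bound from the previous scale.

\begin{lemma}[Non-random fluctuations]\label{lem:deficit}
For large $w$ we have $\Psi(w)\le Cw$.
\end{lemma}

\begin{proof}
Let $w'\coloneqq w/(8q)$ and $\sigma\coloneqq\lfloor\ell(w')\rfloor$, so that $c\ell\le\sigma\le\ell$. We will show that
\begin{equation}\label{goal}
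\psi_w(qn)\le4q\Psi(w')+Cw\qquad\text{for all }0\le n\le\ell/q .
\end{equation}
Since $\psi_w(1)\le\lambda\le w$, this gives $\Psi(w)/w\le\frac12\Psi(w')/w'+C$. The lemma then follows, because $\Psi$ is locally bounded.

By Lemma \ref{lem:key} and $G_w\ge G_{w'}$,
\begin{equation}\label{short}
\psi_w(j)\le\Psi(w')+Cw\qquad\text{for }0\le j\le\sigma .
\end{equation}
By subadditivity, this proves \eqref{goal} when $n\le3\sigma$. Assume that $n>3\sigma$, and put
\[
k\coloneqq n-2\sigma,\qquad h\coloneqq\lceil\delta\sigma\rceil,\qquad\theta\coloneqq\frac1{2w}.
\]
Let $Q\coloneqq\{x\in\Lambda:|x|\le C_2h\}$, where $C_2=C_2(d)$ is so large that $\Lambda=h\Lambda+Q$. For $z\in h\Lambda$, let
\[
L^*(z)\coloneqq\max_{x,x'\in Q}L_{Y_w}(x,\,k\one+z+x'),
\]
where unordered pairs of endpoints have passage time $-\infty$.

Cut a path from $0$ to $Nk\one$ at the times $k,2k,\dots$, and round its transversal positions to $h\Lambda$. By independence and Jensen's inequality, $e^{\theta G_w(Nk\one)}\le\bigl(\sum_z\E e^{\theta L^*(z)}\bigr)^N$. Letting $N\to\infty$, we get
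\begin{equation}\label{blocks}
e^{\theta\lambda k}\le\sum_{z\in h\Lambda}\E e^{\theta L^*(z)}.
\end{equation}

Next, extend a path attaining $L^*(z)$ backwards to $-\sigma\one$ and forwards to $(k+\sigma)\one+z$. Both extensions have displacement in $\sigma\one+Q$, which lies in $\Z_+^q$ since $\delta\to0$. They use weights independent of those in the time interval $(0,k]$. Conditioning on the latter and using Jensen's inequality, we find
\begin{equation}\label{extend}
\E e^{\theta L^*(z)}\le e^{-2\theta G_*}\,\E e^{\theta L_{Y_w}(0,n\one+z)},\qquad G_*\coloneqq\min_{x\in Q}G_w(\sigma\one+x).
\end{equation}
For $x\in Q$ we have $\lambda\Delta(\sigma\one+x)\le C\lambda\delta^2\sigma\le Cw$. So \eqref{curvL} and \eqref{short} give
\begin{equation}\label{Gstar}
G_*\ge\lambda\sigma-\Psi(w')-Cw .
\end{equation}

Let $v=n\one+z\in\Z_+^q$. The $q$ cyclic permutations of $v$ add up to $qn\one$, so superadditivity gives $G_w(v)\le\lambda n-\psi_w(qn)/q$. By \eqref{gplus}, \eqref{Delta} and \eqref{ident}, we have $g_{w,1}(v)\le\lambda n+Cw-cw|z|^2/h^2$. Since $\phi_\theta(Y_w)\le\frac12Y_w+\frac12Y_{w,1}$, Lemma \ref{lem:exp} yields
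\[
\frac1\theta\log\E e^{\theta L_{Y_w}(0,v)}\le\frac12G_w(v)+\frac12g_{w,1}(v)\le\lambda n-\frac{\psi_w(qn)}{2q}+Cw-cw\,\frac{|z|^2}{h^2}.
\]
Insert this and \eqref{Gstar} into \eqref{extend}, and then into \eqref{blocks}. The sum of $e^{-c|z|^2/h^2}$ over $z\in h\Lambda$ is a constant. We obtain
\[
\lambda k\le\lambda n-2\lambda\sigma+2\Psi(w')-\frac{\psi_w(qn)}{2q}+Cw,
\]
which is \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
By Lemma \ref{lem:deficit} and subadditivity, $\psi_w(n)\le C(w+\rho n)$ for all $n$. Together with \eqref{curvL}, this proves \ref{f1}.

For \ref{f2}, let $\eta\le1/8$, and define $\Xi$ with $V=Y_w$, $\theta=1/w$ and $J=0$. Then $\phi_\theta(V)\le Y_{w,1}$. Split a geodesic from $0$ to $v$ along its $w$-skeleton and use \eqref{gplus}. This gives
\begin{equation}\label{upper}
L(0,v)\le(\lambda+C\rho)t(v)+\Xi(v)+w\,\Pi^{1-2\eta}(v).
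\end{equation}
Take $\eta=1/8$. Since $\Delta(P)\ge\Delta(v)$ for all $P$, we have $w\Pi^{3/4}(v)\le w\Pi^{1/4}(v)-\frac12\lambda\Delta(v)$. Now \ref{f2} follows from Lemmas \ref{lem:Xi} and \ref{lem:UI}.

Part \ref{f3} follows from \ref{f1}, the inequality $G\ge G_w$, and \ref{f2} with $T=2$.
\end{proof}

We record a lower bound that matches \eqref{upper}. Let $\cF_w$ be the $\sigma$-algebra generated by the field $(X-w)_+$. The law of $X$ given $X\le w$ stochastically dominates that of $Y_w$. We can therefore construct a copy $Y'$ of the field $Y_w$, independent of $\cF_w$, with $X\ge Y'+(X-w)_+$. Apply Proposition \ref{prop:finite}\ref{f1} to $Y'$ between consecutive sites of an $\cF_w$-measurable $w$-skeleton $P$ from $0$ to $v$. For fixed $\eta\in(0,1)$ and large $w$, this gives
\begin{equation}\label{lower}
\E[L(0,v)\mid\cF_w]\ge(\lambda-C\rho)t(v)+X(P)-(1+\eta)\lambda\Delta(P)-Cw(|P|+1).
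\end{equation}

\subsection{The continuum limit}

\begin{lemma}\label{lem:limit}
The function $\cM$ is finite and non-decreasing. For $T\ge1$ and $\gamma\in[\frac12,2]$, with $n=\lfloor T\ell\rfloor$,
\[
\lim_{w\to\infty}\E\,\Pi^\gamma(n\one)=\cM\bigl(\gamma^{-d/(d+2)}T\bigr).
\]
\end{lemma}

\begin{proof}
Identify $\one^\perp$ isometrically with $\R^d$, and assign to a site $p$ the coordinates
\[
\tau=\frac{t(p)}\ell,\qquad\xi=\frac{x(p)}{\sqrt q\,\delta\ell},\qquad y=\frac{X(p)}w .
\]
The volume element of $\R^q$ is $\sqrt q\dd t\dd x$. By \eqref{ident}, the sites therefore have density $q^{q/2}w^q$ in the coordinates $(\tau,\xi)$, and their mesh tends to zero. Fix $R$. By \eqref{tail} and \eqref{norm}, the sites with $0<\tau\le n/\ell$, $|\xi|\le R$ and $y>1$ converge in distribution to the Poisson process of \eqref{Mdef}, restricted to the corresponding region.

The limit has finitely many points, with distinct times in $(0,T)$. Consider configurations converging to such a limit. Since $\delta\to0$, their sites eventually form a chain between $0$ and $n\one$. By \eqref{Delta} and \eqref{ident}, the quantity $\lambda\Delta(P)/w$ converges to the energy for each subsequence $P$ of this chain. Let $\Pi^{\gamma,R}$ be the maximum defining $\Pi^\gamma=\Pi^\gamma(n\one)$, restricted to sites with $|\xi|\le R$. Then $\Pi^{\gamma,R}$ converges in distribution to the restricted Poisson maximum, with the energy multiplied by $\gamma$. The means converge too, by Lemma \ref{lem:UI} and $0\le\Pi^{\gamma,R}\le\Pi^{1/4}$.

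A skeleton containing a site with $|\xi|>R$ has $\lambda\Delta(P)/w\ge cR^2/T$. Hence
\[
0\le\Pi^\gamma-\Pi^{\gamma,R}\le(\Pi^{1/4}-cR^2/T)_+ .
\]
By Lemma \ref{lem:UI}, the mean of the right side tends to $0$ as $R\to\infty$, uniformly in $w$. By monotone convergence, $\E\Pi^\gamma$ thus converges to the expected unrestricted Poisson supremum, and this is finite. The map $(\tau,\xi)\mapsto(\gamma^{-d/(d+2)}\tau,\gamma^{1/(d+2)}\xi)$ preserves volume and multiplies the energy by $\gamma$. This identifies the limit.

Finally, removing a vertex from a polygonal path does not increase its energy. So $\cM$ is superadditive. As it is non-negative, it is non-decreasing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:incr}]
Let $\eta\coloneqq\e/4$ and $n\coloneqq\lfloor T\ell\rfloor$. Use \eqref{upper} for an upper bound on $G(n\one)$. For a lower bound, use \eqref{lower} with a skeleton attaining $\Pi^{1+2\eta}(n\one)$, and note that $Cw|P|-\eta\lambda\Delta(P)\le\cN_{C,\eta}(n\one)$. With Lemma \ref{lem:Xi}, we get
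\[
\E\,\Pi^{1+2\eta}(n\one)-C_\e T\le\frac{G(n\one)-\lambda(w)n}w\le\E\,\Pi^{1-2\eta}(n\one)+C_\e T .
\]
On the other hand $n\le\ell(Tw)$. So Proposition \ref{prop:finite}\ref{f3}, applied at the level $Tw$, gives
\[
\Bigl|\frac{G(n\one)-\lambda(w)n}{Tw}-\frac n{T\ell}\,I(w,T)\Bigr|\le C,
\]
where $C$ does not depend on $T$. Let $w\to\infty$ and apply Lemma \ref{lem:limit}. Since $(1+2\eta)^{-1}\ge1-\e$ and $(1-2\eta)^{-1}\le1+\e$, the bounds on $I(w,T)$ follow.

It remains to prove that $\cM(T)\ge cT\log T$. This follows from the insertion of one scale at a time, as in \cite{GGN,BSV}. Let $\cM_j$ be defined like $\cM$, using only points with $y\le4^j$, and let $\alpha_j\coloneqq\inf_{T\ge4^j}\cM_j(T)/T\ge0$. Take $T\in[4^{j+1},2\cdot4^{j+1}]$. With probability at least $c$, there is a Poisson point with
\[
T/4\le\tau\le3T/4,\qquad|\xi|\le T/8,\qquad4^j<y\le4^{j+1}.
\]
If so, pass through the first such point, and optimize over the independent points with $y\le4^j$ before and after it. The Poisson process is invariant under shears. Hence the expected optimum over a displacement $(\tau,\xi)$ equals $\cM_j(\tau)-|\xi|^2/(2\tau)$. The new point brings weight at least $T/8$ and costs at most $T/16$. If there is no such point, use only the points with $y\le4^j$. Altogether $\cM_{j+1}(T)\ge(\alpha_j+c/16)T$. By superadditivity this extends to all $T\ge4^{j+1}$. So $\alpha_j\ge cj/16$, which completes the proof.
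\end{proof}

\section{Concentration and fluctuations}\label{sec:fluc}

In this section $n$ is large and $w=w_n$ is as in \eqref{wn}. Thus $\ell\sim n$, and it suffices to prove Theorems \ref{thm:fluc} and \ref{thm:tf} with the scales $w$ and $\delta n$. By \eqref{ident},
\begin{equation}\label{identn}
\lambda\delta^2n=\rho n\sim w,\qquad n(\delta n)^d\sim w^q .
\end{equation}

\subsection{The passage time}

\begin{proof}[Proof of Theorem \ref{thm:fluc}]
By Proposition \ref{prop:finite}\ref{f2}--\ref{f3}, the variables $(L_n-\E L_n)_+/w$ are uniformly integrable. Since $\E|L_n-\E L_n|=2\E(L_n-\E L_n)_+$, this proves the upper bound. It also shows that
\begin{equation}\label{L1}
\E|L_n-\lambda n|\le Cw .
\end{equation}

By \eqref{identn}, there are at least $cw^q$ sites $p$ with $n/3\le t(p)\le2n/3$ and $|x(p)|\le\delta n$. For $K\ge1$, let $A$ be the event that one of them has weight above $Kw$. Then $A\in\cF_w$ and $\P(A)\ge cK^{-q}$. On $A$, apply \eqref{lower} to the skeleton consisting of one such site. This skeleton has $\lambda\Delta(P)\le Cw$. Therefore, for a constant $C_3>0$,
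\[
\E[L_n\mid\cF_w]\ge\E L_n+(K-C_3)w\qquad\text{on }A .
\]
Given $s\ge0$, choose $K=C_3+s+1$. Then $\E(L_n-\E L_n-sw)_+\ge cK^{-q}w$. The case $s=0$ is the lower bound on $\E|L_n-\E L_n|$. For general $s$, uniform integrability implies that $\P(L_n-\E L_n>sw)$ is bounded away from $0$.
\end{proof}

\subsection{The geodesic}
The upper bound compares curvature with fluctuations, as in the work of Newman and Piza \cite{NP}. We use a stopping argument in place of a union bound over sites.

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:tf}]
We show that some geodesic has $\TF>s\delta n$ with probability at most $Cs^{-2}$. We may assume that $s$ exceeds a large constant $s_0$. Since $\TF\le\sqrt q\,n$ always, we may also assume that $s\le1/\delta$. Put $r\coloneqq s\delta n\le n$ and
\[
\cS\coloneqq\{p\in\Z^q\cap[0,n\one]:r\le|x(p)|\le r+1\}.
\]
Every path with $\TF>r$ meets $\cS$. We claim that for some $c_1>0$,
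\begin{equation}\label{claim}
\P\bigl(L(0,p)\ge\lambda t(p)-c_1s^2w\text{ for some }p\in\cS\bigr)\le Cs^{-2}.
\end{equation}

By \eqref{Delta} and \eqref{identn}, we can fix $c_1$ so that $\frac12\lambda\Delta(2n\one+z)\ge4c_1s^2w$ for all $z\in\Lambda$ with $r/2\le|z|\le2r$. Given a small $\e>0$, cover $\cS$ by at most $C\e^{-d}$ cells of the form $\{p\in\cS:|x(p)-z|\le\e r\}$, with $z$ as above. Fix one cell and put $v\coloneqq2n\one+z$. For $p$ in the cell, $v-p\in\Z_+^q$ has time in $[n,2n]$. So Proposition \ref{prop:finite}\ref{f1} gives
\[
G(v-p)\ge\lambda(2n-t(p))-C\e^2s^2w-Cw\ge\lambda(2n-t(p))-2c_1s^2w,
\]
once $\e$ is fixed small enough and $s_0$ large enough.

Let $A$ be the event that some site of the cell satisfies the inequality in \eqref{claim}. On $A$, let $p^*$ be such a site of least time, with ties broken lexicographically. The event $\{p^*=p\}$ depends only on sites of time at most $t(p)$, so it is independent of $L(p,v)$. Since $L(0,v)\ge L(0,p^*)+L(p^*,v)$, we obtain
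\[
\E[L(0,v)\ind_A]\ge(2\lambda n-3c_1s^2w)\,\P(A).
\]
By Proposition \ref{prop:finite}\ref{f2}, it follows that
\[
c_1s^2w\,\P(A)\le\E\bigl(L(0,v)-2\lambda n+4c_1s^2w\bigr)_+\le Cw .
\]
Summing over the cells proves \eqref{claim}.

The reflection $p\mapsto n\one-p$ preserves $\cS$ and the law of the weights. So \eqref{claim} also shows that, outside an event of probability $Cs^{-2}$,
\[
L(p,n\one)\le X(n\one)+\lambda(n-t(p))-c_1s^2w\qquad\text{for all }p\in\cS .
\]
If a geodesic meets $\cS$ and neither exceptional event occurs, then $L_n\le X(n\one)+\lambda n-2c_1s^2w$. By \eqref{L1} and Markov's inequality, this has probability at most $Cs^{-2}$.
\end{proof}

For the lower bound, we observe that a path confined to a thin cylinder cannot benefit from the top scales.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:tf}]
Fix a large $s$, and let $w'\coloneqq w/s$. All estimates below hold for $n$ large depending on $s$, with constants independent of $s$. Let $\mathcal C$ be the set of sites $p\in[0,n\one]$ with $|x(p)|\le\delta n/s$. By \eqref{identn}, it has at most $Cw^qs^{-d}$ elements. Hence
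\[
Z_1\coloneqq\sum_{p\in\mathcal C}X(p)\ind_{X(p)>w'}\qquad\text{satisfies}\qquad\E Z_1\le Cw^qs^{-d}(w')^{-d}=Cw .
\]
Lemma \ref{lem:exp} with $\theta=1/w'$ shows that
\[
Z_2\coloneqq\bigl(L_{Y_{w'}}(0,n\one)-\lambda_1(w')n\bigr)_+\qquad\text{satisfies}\qquad\E Z_2\le w' .
\]
By Proposition \ref{prop:incr} with $T=s$, we have $\lambda(w)-\lambda(w')\ge c\rho\log s$. By Lemma \ref{lem:key}, $\lambda_1(w')\le\lambda(w')+C\rho$. For large $s$ it follows that $\lambda_1(w')n\le\lambda n-cw\log s$.

If some geodesic stays in $\mathcal C$, then $L_n\le Z_1+Z_2+\lambda_1(w')n$, and therefore
\[
cw\log s\le|L_n-\lambda n|+Z_1+Z_2 .
\]
By \eqref{L1}, the right side has mean at most $Cw$. Markov's inequality bounds the probability of this event by $C/\log s$.
\end{proof}

\end{document}
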